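\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\swapnumbers
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[subsubsection]{Remark}

\def\CC{\mathbb{C}}
\def\NN{\mathbb{N}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\newcommand\cC{\mathcal{C}}
\newcommand\cD{\mathcal{D}}
\newcommand\cF{\mathcal{F}}
\newcommand\cZ{\mathcal{Z}}
\newcommand\Ofin{\mathcal{O}_k^{fin}}
\newcommand\YD{\mathcal{YD}}
\newcommand\g{\mathfrak{g}}
\newcommand\gl{\mathfrak{gl}}
\newcommand\fsl{\mathfrak{sl}}
\newcommand\fn{\mathfrak{n}}
\newcommand\fB{\mathfrak{B}}
\newcommand\sF{\mathsf{F}}
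\newcommand\one{\mathbf{1}}
\newcommand\id{\mathrm{id}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\End{\operatorname{End}}
\newcommand\Ind{\operatorname{Ind}}
\newcommand\Res{\operatorname{Res}}
\newcommand\gr{\operatorname{gr}}
\newcommand\str{\operatorname{str}}
\newcommand\re{\operatorname{Re}}
\newcommand\at{\operatorname{at}}
\newcommand\ket[1]{|#1\rangle}

\begin{document}

\title{The Kazhdan-Lusztig correspondence\\ for affine $\mathfrak{gl}(m|n)$ at rational levels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $V_k(\gl(m|n))$ be the simple affine vertex operator superalgebra at a level such that $k+m-n=p/q$ in lowest terms, with $q>0$ and $p\geq m$. This includes every integer level $k\geq n$. We prove that its Kazhdan-Lusztig category is a rigid braided tensor category. We then prove that the subcategory with semisimple Cartan action is braided tensor equivalent to the category of Yetter-Drinfeld modules for a Hopf algebra in the Kazhdan-Lusztig category of $\gl(m)\oplus\gl(n)$. For $p>m$, this Hopf algebra is the Nichols algebra of the odd bifundamental module. The result is a Kazhdan-Lusztig correspondence with quantum $\gl(m|n)$ at a root of unity, semisimplified in the $\fsl(m)$ direction. As applications, we obtain projective covers and fusion rules for Wakimoto modules.
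\end{abstract}

\tableofcontents

\section{Introduction}

The chiral algebra of a Wess-Zumino-Witten (WZW) theory on a supergroup is an affine vertex operator superalgebra. Its modules are expected to form a non-semisimple ribbon category described by a quantum supergroup. The levels of most interest are integers, so that the quantum parameter is a root of unity.

Creutzig, McRae and Yang constructed this ribbon category for $\gl(1|1)$ in \cite{CMY1}. They asked for a Kazhdan-Lusztig correspondence with quantum $\gl(1|1)$, and for an understanding of affine superalgebras of higher rank. The first problem was solved in \cite{CLR}. Here we establish rigidity and the correspondence for $\gl(m|n)$, for all $m$ and $n$, at the non-critical rational levels whose shifted numerator is not too small.

\subsection{Results}

Let $\g=\gl(m|n)=\g_{-1}\oplus\g_0\oplus\g_1$ with $m,n\geq1$, where $\g_0=\gl(m)\oplus\gl(n)$. We assume throughout that
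\begin{equation}\label{eq:level}
\kappa:=k+m-n=\frac pq,\qquad p,q\in\ZZ_{>0}\ \text{coprime},\qquad p\geq m.
\end{equation}
Exchanging $m$ and $n$ changes the sign of $\kappa$, so the levels $\kappa=-p/q$ with $p\geq n$ are covered as well. Let $V=V_k(\g)$ be the simple affine vertex operator superalgebra. Following \cite{CMY1}, we write $KL_k$ for the category of its finite-length grading-restricted generalized modules, and $\Ofin$ for the subcategory on which the Cartan subalgebra acts semisimply.

The even subalgebra enters through the simple vertex operator algebra
\[
A_0=H\otimes V_{\kappa-m}(\fsl(m))\otimes V_{-\kappa-n}(\fsl(n)),
\]
where $H$ is a rank-two Heisenberg algebra. The level of $\fsl(m)$ is admissible and that of $\fsl(n)$ is negative. Let $\cC$ be the category of finite-length grading-restricted generalized $A_0$-supermodules with semisimple Cartan action. Tensoring an object $M$ of $\cC$ with $mn$ pairs of free fermions gives a $\widehat\g$-module $K(M)$, the Wakimoto module.

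\begin{theorem}\label{thm:intro1}
Assume \eqref{eq:level}.
\begin{enumerate}
\item $KL_k$ is the category of all $C_1$-cofinite grading-restricted generalized $V$-modules. Both $KL_k$ and $\Ofin$ are rigid braided ribbon categories, with the vertex algebraic tensor structure of \cite{HLZ}.
\item For $M$ in $\cC$, the module $K(M)$ lies in $\Ofin$. If $M$ is simple, then $K(M)$ has a simple socle $L(M)$, and $M\mapsto L(M)$ is a bijection between the simple objects of $\cC$ and those of $KL_k$.
\end{enumerate}
\end{theorem}

Our main theorem determines the braided tensor category $\Ofin$ completely.

\begin{theorem}\label{thm:intro2}
Assume \eqref{eq:level}. There is a graded Hopf algebra $B=B_0\oplus\dots\oplus B_{mn}$ in $\cC$, with $B_0=\one$, and a braided tensor equivalence
\[
\Ofin\cong\YD_B^B(\cC)
\]
with its category of Yetter-Drinfeld modules. If $p>m$, then $B$ is the Nichols algebra $\fB(X)$ of the simple odd module $X$ whose lowest conformal weight space is $\g_1$.
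\end{theorem}

For $p>m$, the right side is a quantum supergroup category at $\zeta=e^{\pi i/\kappa}$. Indeed, the $\fsl(n)$ factor of $\cC$ is the category of finite-dimensional type $1$ modules for Lusztig's quantum group \cite{KL}, and the $\fsl(m)$ factor is the semisimplified category of tilting modules \cite{F,LW}. Passing to Yetter-Drinfeld modules for $\fB(X)$ adjoins the odd generators by double-bosonization \cite{Ma2}. This is the form in which quantum supergroups and their partial semisimplifications are described in \cite[Sec.~6]{CLR} and \cite{CL}.

Two cases are of particular interest. For integers $k>n$, the theorem identifies the tensor category of the chiral $GL(m|n)$ WZW theory. For $m=1$, nothing is semisimplified and the universal affine vertex superalgebra is simple \cite{GK}. We then get the direct analogue for $\gl(n|1)$ of the negative-level theorem of Kazhdan and Lusztig. Section \ref{sec:apps} gives consequences for fusion rules and projective covers.

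\subsection{Earlier work and the method of proof}

Kazhdan-Lusztig correspondences for affine superalgebras have been proved for $\gl(1|1)$ \cite{CLR}, for related solvable superalgebras \cite{CN}, and for $\mathfrak{osp}(1|2n)$ at irrational levels \cite{CMY2}. Geer proved a Drinfeld-Kohno theorem for a formal parameter \cite{Ge}. Rigidity and the correspondence for superalgebras of type I were proposed as a problem in \cite{CMSY}. At rational levels, rigidity is known at boundary admissible levels, where the category is semisimple \cite{LiW}. At positive integer levels, Kac and Wakimoto classified the simple integrable highest-weight modules by odd reflections \cite{KW}, and Gorelik and Serganova studied the abelian category for $\fsl(m|1)$ \cite{GS}.

We use three important ingredients from the literature. The first is the free field realization $V\subseteq A$ of Quella and Schomerus \cite{QS}. The second is McRae's recent rigidity theorem \cite{Mc1}, which reduces rigidity to a finite-length statement. The third is the strategy of Creutzig, Lentner and Rupert \cite{CLR}: regard $A$ as a commutative algebra, describe its non-local modules by a Hopf algebra, and recover the $V$-modules as a relative Drinfeld center.

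For $\gl(1|1)$ this strategy can draw on an explicit description of the abelian category. We replace that description with a numerical invariant of simple modules, the \emph{degree}, which is read off from the extremal vectors of very large charge. We show that $p\geq m$ confines the degrees in a highest-weight module to an interval of length $mn$, and this gives finite length. We then show that degree is subadditive under fusion. This filters every non-local $A$-module by local ones, and the associated graded functor produces $B$. A single generic Wakimoto module then suffices to prove the equivalence. We do not need screening operators, explicit correlation functions or a computation of extension groups.

\subsection{Outlook}

The condition $p\geq m$ is exactly the condition for the free field realization to descend to $V$ (Remark \ref{rem:sharp}), and we prove nothing for $p<m$. For $p=m$ we obtain the equivalence but do not identify $B$. When $p=m\geq2$ the object $X$ is absent from $\cC$, so a different description of $B$ is needed. It would also be interesting to treat $\mathfrak{osp}(2|2n)$ by the same method, and to construct $3$-manifold invariants from the categories obtained here.

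\section{Tensor categories of \texorpdfstring{$\widehat{\gl(m|n)}$}{affine gl(m|n)}-modules}

In this section we prove Theorem \ref{thm:intro1}. Modules are $\ZZ_2$-graded and morphisms are even, so that Koszul signs are part of the braiding. As in \cite{CMY1}, we use the results of \cite{HLZ,CKM} in their superalgebra form.

\subsection{The free field realization}\label{subsec:ff}

Let $\epsilon_1,\dots,\epsilon_m,\epsilon'_1,\dots,\epsilon'_n$ be the weights of $\CC^{m|n}$. They are orthogonal, with $(\epsilon_i,\epsilon_i)=1$ and $(\epsilon'_j,\epsilon'_j)=-1$. The set $R$ of roots of $\g_1$ consists of the $r:=mn$ elements $\beta_{ij}=\epsilon_i-\epsilon'_j$. Let $e_{\pm\beta}$ be the corresponding matrix units, let $2\rho_1$ be the sum of the roots in $R$, and let $\rho=\rho_0-\rho_1$ be the standard Weyl vector. Then
\begin{equation}\label{eq:pairings}
(\beta_{ij},\beta_{i'j'})=\delta_{ii'}-\delta_{jj'},\quad(2\rho_1,\beta_{ij})=n-m,\quad(\rho,\beta_{ij})=m+1-i-j.
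\end{equation}
The center of $\g_0$ is spanned by the identity matrix $E$ and the projection $N$ onto $\CC^{m|0}$. We call eigenvalues of $N_0$ \emph{charges}. Modes of $\g_{\pm1}$ change the charge by $\pm1$.

We define $\widehat\g$ using the form $k\str(xy)+\str(x)\str(y)$ and write $y(j)=y\otimes t^j$. Since $k\neq0$, an automorphism of $\g$ carries this form to $k\str(xy)$, so the second term is only a normalization. With it, a highest-weight vector of weight $\lambda$ has conformal weight $(\lambda,\lambda+2\rho)/2\kappa$. Let $V^k(\g)$ be the universal affine vertex operator superalgebra. Let $\widetilde A_0$ be the universal affine vertex algebra of $\g_0$ for the form $\kappa\str(xy)$ minus half the Killing form of $\g_0$. Its simple quotient is $A_0$.

Let $\sF$ be the free fermion vertex superalgebra with generators $b_\beta,c_\beta$ ($\beta\in R$) of conformal weights $1$ and $0$. For $s\in\ZZ$, the charged vacuum $\ket s\in\sF$ is annihilated by $b_\beta(j)$ for $j\geq-s$ and by $c_\beta(j)$ for $j>s$. Up to sign, $\ket s=\prod_{\beta}b_\beta(-s)\ket{s-1}$. It has weight $2s\rho_1$, charge $rs$ and conformal weight $rs(s+1)/2$.

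\begin{prop}[\cite{QS}]
There is a homomorphism $V^k(\g)\to\widetilde A_0\otimes\sF$ with
\[
e_\beta\mapsto b_\beta\quad(\beta\in R),\qquad y\mapsto y+y^\sF\quad(y\in\g_0).
\]
Here $y^\sF$ is the normally ordered $bc$-bilinear whose zero mode acts on the $b_\beta$ as $y$ acts on $\g_1$. The conformal vector maps to the sum of the Sugawara vector of $\widetilde A_0$, the conformal vector of $\sF$, and the derivative of a current in the center of $\g_0$.
\end{prop}

Thus $K(M)=M\otimes\sF$ is a $\widehat\g$-module for every $\widetilde A_0$-module $M$. We set $A=A_0\otimes\sF$.

We recall what is known about $\cC$. It is a rigid braided tensor category. By \cite{Mc2}, it is the Deligne product of the category of superspaces with the following three categories.
\begin{enumerate}
\item The semisimple category of Fock modules for $H$ \cite{CKLR}.
\item The ordinary $V_{\kappa-m}(\fsl(m))$-modules. These form a fusion category whose highest weights and fusion rules are those of $\fsl(m)$ at level $p-m$ \cite{Ar,CHY,C}.
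\item The Kazhdan-Lusztig category of $\fsl(n)$ at level $-\kappa-n$. It is braided equivalent to the category of finite-dimensional type $1$ modules for Lusztig's quantum group at $\zeta^{-1}$ \cite{KL,Zh}.
\end{enumerate}
The derivative term in the conformal vector changes neither intertwining operators nor the braided tensor structure. The category $\cC$ is graded by the eigenvalue of $N_0$, which for objects of $\cC$ we call the \emph{degree}.

\subsection{Odd reflections and the degree}\label{subsec:odd}

Fix a real diagonal matrix $\eta$ such that $|\alpha(\eta)|<\frac12$ for all roots $\alpha$, $\alpha(\eta)>0$ for positive even roots, and the numbers $\beta(\eta)$ for $\beta\in R$ are distinct. For $x\in\RR$, let $\fn_x\subseteq\widehat\g$ be spanned by those $y(j)$, with $y$ of weight $\alpha$, for which $j+\alpha(xN+\eta)>0$. For $s\in\ZZ$ we have
\[
\fn_{s+1/2}=\widehat\fn_0\oplus t^{-s}\g_1[t]\oplus t^{s+1}\g_{-1}[t],
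\]
where $\widehat\fn_0$ is the standard positive part of $\widehat\g_0$. The standard positive part of $\widehat\g$ is $\fn_{1/2}$. The subalgebra $\fn_x$ changes only at the points $x=s-\beta(\eta)$, which we call the \emph{walls} $(s,\beta)$. As $x$ increases through this wall, $e_{-\beta}(s)$ is replaced by $e_\beta(-s)$.

We recall the odd reflection rule. Suppose $u$ has weight $\lambda$ and is annihilated by $\fn_x$ just before the wall $(s,\beta)$. Then $u'=e_\beta(-s)u$ is annihilated by $\fn_x$ just after the wall, and
\begin{equation}\label{eq:odd}
e_{-\beta}(s)u'=\big((\lambda,\beta)-sk\big)u.
\end{equation}
If the scalar is non-zero, $u$ and $u'$ generate the same submodule. If it is zero and the module is simple, then $u'=0$ and $u$ is a highest-weight vector on both sides. In the second case we call the wall \emph{atypical} for the module. The same reasoning applies as $x$ decreases.

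Set $\rho_{1/2}=\rho$, and let $\rho_x$ decrease by $\beta$ as $x$ increases through a wall $(s,\beta)$. Next to this wall, $\rho_x+2s\rho_1$ is the Weyl vector of a Borel subalgebra of $\g$ having $\pm\beta$ as a simple root. Hence $(\rho_x,\beta)=s(m-n)$ by \eqref{eq:pairings}. In terms of $\nu=\lambda+\rho_x$, the scalar in \eqref{eq:odd} is therefore $(\nu,\beta)-s\kappa$. For a simple module, $\nu$ decreases by $\beta$ at an atypical wall and is unchanged at all other walls.

\begin{lemma}\label{lem:walls}
Let $L$ be a simple grading-restricted $V^k(\g)$-module. For each $\beta\in R$, at most one wall $(s,\beta)$ is atypical for $L$. Thus the number $\at(L)$ of atypical walls is at most $r$.
\end{lemma}

\begin{proof}
The weights of $L$ are integral for $\fsl(m)\oplus\fsl(n)$, so the class of $(\nu,\beta)$ modulo $\ZZ$ depends neither on $\beta$ nor on $x$. Hence all atypical walls have $s$ in a single class modulo $q$.

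Fix $\beta=\beta_{ij}$. For $s$ in this class, let $D(s)$ be the value of $s\kappa-(\nu,\beta)$ at the wall $(s,\beta)$. An atypical wall $(s',\beta')$ adds $(\beta',\beta)$ to $-(\nu,\beta)$. This pairing is negative only for the $m-1$ roots $\beta_{i'j}$ with $i'\neq i$, and then it is $-1$. Each of these roots has exactly one wall in the given class between $(s,\beta)$ and $(s+q,\beta)$. Therefore
\[
D(s+q)-D(s)\geq p-(m-1)>0,
\]
and $D$ vanishes at most once.
\end{proof}

Let $u_s\in L$ be the highest-weight vector for $\fn_{s+1/2}$. By the lemma, $u_s$ is proportional to $\prod_\beta e_\beta(-s)u_{s-1}$ when $|s|$ is large. So there are weights $\lambda^\pm$, dominant integral for $\fsl(m)\oplus\fsl(n)$, such that $u_s$ has weight $\lambda^\pm+2s\rho_1$ for $\pm s\gg0$. We define the \emph{degree} of $L$ by
\[
\deg L=\lambda^+(N),\qquad\text{so that}\qquad\lambda^-(N)=\deg L+\at(L).
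\]

For any module $W$, let $h_W(s)$ be the infimum of the real parts of the eigenvalues of $L_0-(s+\frac12)N_0$. For $W=L$ the infimum is attained on $u_s$. For $\pm s\gg0$, this vector has charge $\lambda^\pm(N)+rs$, and its conformal weight is $rs(s+1)/2$ plus a constant. Thus
\begin{equation}\label{eq:asymp}
h_L(s)=-\tfrac r2s^2-s\re\lambda^\pm(N)+O(1)\qquad(s\to\pm\infty).
\end{equation}
The contragredient satisfies $h_{L'}(s)=h_L(-s-1)$, and its charges are the negatives of those of $L$. Comparing linear terms gives
\begin{equation}\label{eq:dual}
\deg L+\deg L'=r-\at(L).
\end{equation}

\begin{lemma}\label{lem:bound}
Let $W$ be a grading-restricted generalized $V^k(\g)$-module with charges in $d+\ZZ$. Suppose that for some constant $C$,
\begin{equation}\label{eq:bound}
h_W(s)\geq-\tfrac r2s^2-s\re d-C
\end{equation}
for all $s\gg0$. Then every simple subquotient of $W$ has degree in $d-\NN$. If \eqref{eq:bound} holds for all $s\in\ZZ$, these degrees lie in $\{d,d-1,\dots,d-r\}$.
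\end{lemma}

\begin{proof}
A simple subquotient $L$ has $h_L\geq h_W$ and $\deg L\in d+\ZZ$. Letting $s\to+\infty$ in \eqref{eq:asymp} gives $\deg L-d\leq0$. Letting $s\to-\infty$ gives $\deg L+\at(L)-d\geq0$, and $\at(L)\leq r$.
\end{proof}

If $M$ is a simple grading-restricted $\widetilde A_0$-module of degree $d$, then $K(M)$ satisfies \eqref{eq:bound} for all $s$, since $\ket s$ minimizes $L_0-(s+\frac12)N_0$ on $\sF$. By the Poincar\'e-Birkhoff-Witt theorem, so does any module generated by a standard highest-weight vector of charge $d$.

\subsection{Wakimoto modules and simple objects}

For a $\widehat\g$-submodule $U\subseteq K(M)$, set
\[
\Gamma(U)=\{v\in M\mid v\otimes\ket s\in U\text{ for some }s\}.
\]
Since $U$ is stable under the modes of the $b_\beta$, the condition then holds for all larger $s$.

\begin{lemma}\label{lem:germ}
For any $\widetilde A_0$-module $M$, the space $\Gamma(U)$ is a submodule of $M$. It is non-zero if $U$ is non-zero.
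\end{lemma}

\begin{proof}
Suppose $v\otimes\ket s\in U$ and $y\in\g_0$. Then $U$ contains
\[
y(j)v\otimes\ket s+v\otimes y^\sF(j)\ket s.
\]
For $j\geq0$, the second term is a multiple of $v\otimes\ket s$. For $j<0$, each summand of $y^\sF(j)\ket s$ contains a mode $b_\beta(-i)$ with $s<i\leq s-j$. The product of all these modes kills the second term and sends the first to $\pm y(j)v\otimes\ket{s-j}$. So $y(j)v\in\Gamma(U)$.

Let $\Lambda_s$ be the exterior algebra on the $b_\beta(j)$ with $-s\leq j<s$. Any vector of $K(M)$ lies in $M\otimes\Lambda_s\ket{-s}$ for large $s$. This is a free $\Lambda_s$-module with socle $M\otimes\ket s$, which proves the second assertion.
\end{proof}

\begin{prop}\label{prop:socle}
Let $M$ be a simple grading-restricted $\widetilde A_0$-module of highest weight $\lambda$.
\begin{enumerate}
\item $K(M)$ has a smallest non-zero submodule $L(M)$, and $\deg L(M)=\deg M$. Every simple grading-restricted $V^k(\g)$-module is $L(M)$ for a unique $M$.
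\item The simple subquotients of $K(M)/L(M)$ have degrees in $\deg M-1-\NN$.
\item If $(\lambda+\rho,\beta)\notin\kappa\ZZ$ for all $\beta\in R$, then $K(M)=L(M)$ and $\at(L(M))=0$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $v\in M$ be the highest-weight vector and let $U_s$ be the submodule generated by $v\otimes\ket s$. Then $U_s\subseteq U_{s-1}$, and by Lemma \ref{lem:germ} every non-zero submodule contains some $U_s$. The vector $v\otimes\ket s$ is annihilated by $\widehat\fn_0$ and minimizes $L_0-(s+\frac12)N_0$, so it is annihilated by $\fn_{s+1/2}$. Its shifted weight $\nu$ is $\lambda+\rho$ for every $s$. The odd reflection rule now gives
\begin{equation}\label{eq:stable}
U_s=U_{s-1}\qquad\text{if }(\lambda+\rho,\beta)\neq s\kappa\text{ for all }\beta\in R.
\end{equation}
So the chain stabilizes to a smallest non-zero submodule $L(M)$, which has $\lambda^+=\lambda$. A simple module is determined by the weight and parity of $u_s$ for any one $s$, and hence by $\lambda^+$ and a parity. This gives the bijection.

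(2) By Lemma \ref{lem:bound}, we only need to exclude a simple subquotient of degree $\deg M$. For $s\gg0$, its vector $u_s$ would have the same charge as $v\otimes\ket s$, and its conformal weight would be larger by an integer $D\geq0$ independent of $s$. The subspace of $K(M)$ with this charge and conformal weight is spanned by vectors $w\otimes f$. Here $w$ lies at most $D$ levels above $v$, and $f$ has charge $rs$ and lies at most $D$ levels above $\ket s$. Every such $f$ is obtained from $\ket{s-D}$ by applying modes of the $b_\beta$. The vectors $w$ span a finite-dimensional subspace of $M=\Gamma(L(M))$. So for large $s$, all the $w\otimes f$ lie in $L(M)$, a contradiction.

(3) By \eqref{eq:stable} all the $U_s$ coincide, so $v\otimes\sF\subseteq L(M)$ and no wall is atypical. The vectors $w$ with $w\otimes\sF\subseteq L(M)$ form a submodule of $M$, which must be all of $M$.
\end{proof}

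\begin{prop}\label{prop:embed}
The image of $V^k(\g)$ in $A$ is the simple quotient $V$. Moreover, $L(M)$ is a $V$-module if and only if $M$ is an $A_0$-module.
\end{prop}

\begin{proof}
The image is the submodule $U_0$ of $K(A_0)$. By \eqref{eq:pairings}, $(\rho,\beta)$ is an integer less than $m$. A positive multiple of $\kappa$ that is an integer is at least $p\geq m$. So \eqref{eq:stable} holds for all $s\geq1$, and $U_0=L(A_0)$ is simple. In particular, $K(M)$ is a $V$-module whenever $M$ is an $A_0$-module.

Conversely, suppose $L(M)$ is a $V$-module, and let $a$ lie in the maximal ideal of $\widetilde A_0$. Apply Lemma \ref{lem:germ} to the image $U$ of $V^k(\g)$ in $K(\widetilde A_0)$. Since $\Gamma(U)$ contains the vacuum, it is all of $\widetilde A_0$. Thus some $a\otimes\ket s$ is the image of an element of $V^k(\g)$. This element vanishes in $A$, hence in $V$, so it acts trivially on $L(M)$. For $w\in M$ and $s'\gg0$ we get
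\[
Y(a,z)w\otimes Y(\ket s,z)\ket{s'}=0.
\]
The second factor is non-zero, so $Y(a,z)w=0$.
\end{proof}

\begin{remark}\label{rem:sharp}
If instead $p<m$, then $(\rho,\beta)=p=q\kappa$ for some $\beta$. Some wall with $s=q$ is then atypical for $V$. The vector $\prod_{j=1}^q\prod_\beta e_\beta(-j)\one$ therefore vanishes in $V$, although its image $\pm\ket q$ in $A$ does not.
\end{remark}

\subsection{Finite length and rigidity}

We use the following theorem. The tensor structure is due to Huang and the rigidity to McRae.

\begin{theorem}[\cite{H,Mc1}]\label{thm:mcrae}
Suppose that the $C_1$-cofinite grading-restricted generalized modules for a simple self-contragredient $\ZZ$-graded vertex operator superalgebra are closed under contragredients. Then they form a locally finite abelian rigid braided ribbon category, with duals given by contragredients.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:intro1}]
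Let $W$ be a grading-restricted highest-weight $V$-module, or $K(M)$ for a simple object $M$ of $\cC$. We claim that $W$ has finite length.

By Propositions \ref{prop:socle} and \ref{prop:embed}, each simple subquotient is $L(M_1)$ for a simple object $M_1$ of $\cC$, say of highest weight $\lambda$. The scalar $\lambda(E)$ is determined by $W$. By Lemma \ref{lem:bound} there are at most $r+1$ possibilities for $\lambda(N)$. By admissibility there are finitely many for the $\fsl(m)$ component of $\lambda$.

The standard highest weight $\lambda_0$ of $L(M_1)$ differs from $\lambda$ by a sum of distinct roots in $R$, by Lemma \ref{lem:walls}. The real part of $(\lambda_0,\lambda_0+2\rho)/2\kappa$ is bounded below because $W$ is lower-bounded. Since $\kappa>0$ and the form is negative definite on the weights of $\fsl(n)$, the $\fsl(n)$ component of $\lambda$ is bounded too. So $W$ has finitely many simple subquotients up to isomorphism. Their highest weights lie in finitely many conformal weight spaces of $W$, whose total dimension bounds the length of $W$. This proves the claim, and part (2) of the theorem follows.

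A non-zero $C_1$-cofinite module $W$ has a highest-weight vector of minimal conformal weight. Taking the quotient by the submodule it generates lowers $\dim W/C_1(W)$. So $W$ has a finite filtration by highest-weight modules, and it has finite length by the claim. Conversely, simple modules are $C_1$-cofinite and extensions preserve $C_1$-cofiniteness. Thus the $C_1$-cofinite modules are the objects of $KL_k$, and they are closed under contragredients.

The simple superalgebra $V$ is self-contragredient because its currents are primary. So Theorem \ref{thm:mcrae} applies to $KL_k$. The subcategory $\Ofin$ is closed under subquotients and contragredients. It is closed under tensor products because Cartan zero modes act as derivations of intertwining operators, as in \cite{CMY1}.
\end{proof}

We will also need the following formula, for $M$ simple and $M_1$ arbitrary in $\cC$:
\begin{equation}\label{eq:hom}
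\Hom_V(L(M),K(M_1))\cong\Hom_\cC(M,M_1).
\end{equation}
Indeed, by Lemma \ref{lem:germ} every simple submodule of $K(M_1)$ lies in $K(\operatorname{soc}M_1)$. So we may assume $M_1$ is simple, and then Proposition \ref{prop:socle}(1) applies.

\section{Fusion and the degree filtration}

In this section we show that degree is compatible with tensor products, and we use this to filter non-local $A$-modules. We say that an object of $\Ofin$ has \emph{degrees at most $d$} if all its composition factors have degrees in $d-\NN$.

\subsection{Subadditivity of the degree}

The proof of the next result adapts Nahm's bound on fusion products \cite{Na} to the vectors $u_s$.

\begin{prop}\label{prop:subadd}
If $W_1$ and $W_2$ have degrees at most $d_1$ and $d_2$, then $W_1\boxtimes W_2$ has degrees at most $d_1+d_2$.
\end{prop}

\begin{proof}
By rigidity $\boxtimes$ is exact, so we may assume that $W_i$ is simple of degree $d_i$. Put $W=W_1\boxtimes W_2$. Fix $s$ so large that $u_s\in W_i$ has charge $d_i+rs$ for $i=1,2$. Consider the subalgebras
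\[
\mathfrak p=\bigoplus_{j=-1}^1t^{-js}\g_j[t],\qquad\mathfrak m=\bigoplus_{j=-1}^1t^{-2js-1}\g_j[t^{-1}].
\]
Let $T_i\subseteq W_i$ be the lowest eigenspace of $L_0-sN_0$. It is generated from $u_s$ by $\g_0$ and $t^s\g_{-1}$. Hence it is finite dimensional and $\mathfrak p$-stable, with charges in $d_i+rs-\NN$.

Let $J$ be the space of rational functions of $t$ that vanish at $\infty$ and have poles only at $0$ and $1$. The space
\[
\mathfrak r=\bigoplus_{j=-1}^1\g_j\otimes\big(t(t-1)\big)^{-js}J
\]
acts on $W_1\otimes W_2$ through its expansions at $1$ and $0$. By partial fractions, these two expansions can be prescribed arbitrarily modulo the completion of $\mathfrak p\oplus\mathfrak p$. Also $\mathfrak p$ preserves the filtration of $W_i$ by the number of modes applied to $T_i$. Induction on this number gives
\begin{equation}\label{eq:span}
W_1\otimes W_2=T_1\otimes T_2+\mathfrak r\cdot(W_1\otimes W_2).
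\end{equation}

Suppose $\theta\in W'$ vanishes on $\mathfrak mW$. The expansions at $\infty$ of elements of $\mathfrak r$ lie in the completion of $\mathfrak m$. So by the Jacobi identity, the functional $w_1\otimes w_2\mapsto\langle\theta,w_1\boxtimes w_2\rangle$ vanishes on $\mathfrak r\cdot(W_1\otimes W_2)$. This functional determines $\theta$, and by \eqref{eq:span} it is determined by its restriction to $T_1\otimes T_2$. Thus $W/\mathfrak mW$ is finite dimensional, with charges in $d_1+d_2+2rs-\NN$.

The grading by $L_0-2sN_0$ is bounded below on $W$ and positive on $\mathfrak m$. So $W=\mathcal U(\mathfrak m)T$ for a finite-dimensional graded subspace $T$ with these same charges. Now let $s'>2s$. The only root vectors in $\mathfrak m$ that lower $L_0-(s'+\frac12)N_0$ are the $e_\beta(-j)$ with $2s<j\leq s'$. Each occurs at most once in an ordered monomial, and together they lower it by $r(s'-2s)^2/2$. Therefore, as $s'\to\infty$,
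\begin{align*}
h_W(s')&\geq-s'\re(d_1+d_2+2rs)-\tfrac r2(s'-2s)^2+O(1)\\
&=-\tfrac r2s'^2-s'\re(d_1+d_2)+O(1).
\end{align*}
Lemma \ref{lem:bound} completes the proof.
\end{proof}

\subsection{Non-local modules for the free field algebra}

By Theorem \ref{thm:intro1}, $A$ is an object of $\Ofin$. By \cite{CKM}, it is a commutative algebra in $\Ofin$, and its local modules form the vertex algebraic braided tensor category of those $A$-modules that lie in $\Ofin$. Every $\sF$-module is a multiple of $\sF$, and intertwining operators for $A$ are those for $A_0$ tensored with the vertex operator of $\sF$. Hence $K$ identifies $\cC$ with the braided category of local $A$-modules.

Let $\cD$ be the monoidal category of all right $A$-modules in $\Ofin$, and regard $\cC$ as a subcategory of $\cD$ by means of $K$. Writing $c$ for the braiding, we form $\otimes_A$ using the left action obtained from the right action on $P$ by composing with $c_{P,A}^{-1}$. From now on, $\otimes$ denotes the tensor product in $\cC$ and in $\cD$. Induction
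\[
\cF:\Ofin\to\cD,\qquad W\mapsto W\boxtimes A,
\]
is exact, faithful and monoidal, and it is left adjoint to restriction.

For $P$ in $\cD$ and $d\in\CC$, let $P_{\leq d}$ be the largest $V$-submodule of $P$ with degrees at most $d$. Set $\gr_dP=P_{\leq d}/P_{\leq d-1}$. Since $P$ is a direct sum over cosets of charges modulo $\ZZ$, these submodules give a finite exhaustive filtration of each summand.

\begin{prop}\label{prop:local}
Each $P_{\leq d}$ is an $A$-submodule, and $\gr_dP$ is an object of $\cC$ of degree $d$.
\end{prop}

\begin{proof}
By Propositions \ref{prop:socle} and \ref{prop:embed}, $A$ has degrees at most $0$ and $A/V$ has degrees at most $-1$. The first assertion follows from Proposition \ref{prop:subadd}.

Put $Q=\gr_dP$, and let $\mu_Q$ be the action of $A$ on $Q$. The morphism
\[
\mu_Q\circ(c_{A,Q}c_{Q,A}-\id):Q\boxtimes A\to Q
\]
vanishes on $Q\boxtimes V$, so it factors through $Q\boxtimes(A/V)$. Its image therefore has degrees at most $d-1$. By the definition of $P_{\leq d-1}$, the only such submodule of $Q$ is zero. Thus $Q$ is local, say $Q=K(M)$. Each simple submodule $M_1\subseteq M$ gives a simple submodule $L(M_1)\subseteq Q$, which must have degree $d$. So $M$ has degree $d$.
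\end{proof}

\begin{prop}\label{prop:gr}
The tensor product of $\cD$ is exact, and $\gr=\bigoplus_d\gr_d$ is an exact faithful monoidal functor $\cD\to\cC$ that restricts to the identity on $\cC$.
\end{prop}

\begin{proof}
By Proposition \ref{prop:local}, all simple objects of $\cD$ lie in $\cC$. The subobject $P_{\leq d}$ accounts for precisely those composition factors of $P$ in $\cD$ whose degree is in $d-\NN$. It follows that $P\mapsto P_{\leq d}$ is exact, so $\gr$ is exact and faithful.

Resolve an object $Q$ of $\cD$ by induced modules $\cF(W_\bullet)$. The terms of the complex $P\otimes\cF(W_\bullet)$ are exact functors of $P$. Its higher homology vanishes when $P$ is in $\cC$, since $P$ is then rigid. By the long exact sequence, the higher homology vanishes for every $P$, and therefore $-\otimes Q$ is exact. The other variable is treated in the same way.

By exactness, $P\otimes Q$ is filtered by the subobjects $\sum_{a+b=d}P_{\leq a}\otimes Q_{\leq b}$, with quotients $\bigoplus_{a+b=d}\gr_aP\otimes\gr_bQ$. These quotients have degree $d$, so this is the degree filtration. This gives the monoidal structure on $\gr$.
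\end{proof}

Set $\Res=\gr\circ\cF:\Ofin\to\cC$. This functor is exact and monoidal, so it preserves duals. For simple $M$ and arbitrary $M_1$ in $\cC$, \eqref{eq:hom} and adjunction give
\begin{equation}\label{eq:top}
\Hom_\cD(\cF(L(M)),M_1)\cong\Hom_\cC(M,M_1).
\end{equation}
By Proposition \ref{prop:subadd}, the degrees in $\Res L(M)$ lie in $\deg M-\NN$. Taking $M_1$ of degree $\deg M$ in \eqref{eq:top}, we conclude:

\begin{cor}\label{cor:top}
The component of highest degree in $\Res L(M)$ is $M$.
\end{cor}

\section{The Kazhdan-Lusztig correspondence}

In this section we prove Theorem \ref{thm:intro2}. We first construct the Hopf algebra and the functor, then prove that the functor is an equivalence, and finally identify the Hopf algebra.

\subsection{The Hopf algebra and the functor}

We recall two standard facts about commutative algebras \cite{Sch,CLR}. First, for $P$ in $\cD$ and $M$ local, the braiding $c_{P,M}$ descends to an isomorphism $P\otimes M\to M\otimes P$ in $\cD$. By naturality, $\gr$ sends it to the braiding of $\cC$. Let $\cZ$ be the \emph{relative center} of $\cD$. Its objects are the objects $Z$ of $\cD$ with a half-braiding $Z\otimes P\to P\otimes Z$ that agrees with $c_{Z,P}$ whenever $P$ is in $\cC$. Second, the braidings $c_{W,P}$ define such a half-braiding on $\cF(W)$. Thus $\cF$ lifts to an exact faithful braided tensor functor
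\[
\Phi:\Ofin\to\cZ.
\]

The next proposition is an instance of braided reconstruction \cite[Sec.~9.4]{Ma1}.

\begin{prop}
There is a Hopf algebra $B=\bigoplus_{j\in\NN}B_j$ in $\Ind\cC$, with $B_j$ of degree $j$ and $B_0=\one$, such that $\gr$ identifies $\cD$ with the monoidal category of right $B$-comodules in $\cC$.
\end{prop}

\begin{proof}
The extension of $\gr$ to ind-completions is exact and faithful, and it has a right adjoint $G$ that preserves filtered colimits. Since $\gr$ is a left $\cC$-module functor and $\cC$ is rigid, $G(M)\cong M\otimes G(\one)$. So the comonad $\gr\circ G$ is $-\otimes B$ for the coalgebra $B=\gr G(\one)$. Beck's theorem identifies $\cD$ with the category of right $B$-comodules in $\cC$. The functor $\gr$ is monoidal and carries $c_{P,M}$ to the braiding of $\cC$. This makes $B$ a bialgebra and the identification monoidal.

We have $\Hom(M,G(\one))=\Hom_\cC(M,\one)$ for $M$ in $\cC$, so the largest local subobject of $G(\one)$ is $\one$. By Proposition \ref{prop:local}, the degrees of $B$ therefore lie in $\NN$, and $B_0=\one$. A connected graded bialgebra has an invertible antipode.
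\end{proof}

Write $\mu$, $\Delta$ and $S$ for the product, coproduct and antipode of $B$. A (right-right) Yetter-Drinfeld module is an object $Z$ of $\cC$ with an action $\mathsf a:Z\otimes B\to Z$ and a coaction $\delta:Z\to Z\otimes B$ such that
\begin{multline}\label{eq:YD}
(\id\otimes\mu)(c_{B,Z}\otimes\id)(\id\otimes\delta\mathsf a)(c_{Z,B}\otimes\id)(\id\otimes\Delta)\\
=(\mathsf a\otimes\mu)(\id\otimes c_{B,B}\otimes\id)(\delta\otimes\Delta).
\end{multline}
The relative center of the category of $B$-comodules is $\YD^B_B(\cC)$, and the forgetful functor to comodules has a left adjoint sending $P$ to the free $B$-module $P\otimes B$ \cite{Be,La}. Until we know that $B$ has finite length, this free module is an ind-object. We identify $\cZ$ with $\YD^B_B(\cC)$. The object of $\cC$ underlying $\Phi(W)$ is then $\Res W$.

\subsection{Proof of the equivalence}

For $a\in\CC$, let $\pi_a$ be the even simple object of $\cC$ with highest weight $a(\epsilon_1+\dots+\epsilon_m)$. It is a Fock module tensored with two vacuum modules, so it is invertible with inverse $\pi_{-a}$. Its monodromy with an object of degree $j\in\ZZ$ is $z^j$, where $z=e^{2\pi ia/\kappa}$.

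Assume $a\notin\QQ$ and set $T_a=K(\pi_{-a})'$. By Proposition \ref{prop:socle}(3), $K(\pi_{-a})$ is simple and has no atypical walls. Dualizing Corollary \ref{cor:top} and \eqref{eq:top} shows that $\pi_a$ is the component of lowest degree in $\Res T_a$, and that it is the socle of $\cF(T_a)$ in $\cD$. By \eqref{eq:dual} and Corollary \ref{cor:top}, the highest degree in $\Res T_a$ is $\deg\pi_a+r$.

\begin{prop}\label{prop:free}
The Hopf algebra $B$ has finite length, and its highest degree is $r$. For some $a\notin\QQ$, the action map $\pi_a\otimes B\to\Phi(T_a)$ is an isomorphism.
\end{prop}

\begin{proof}
Let $\psi_a:\pi_a\otimes B\to\Res T_a$ be the action map. Let $\varphi_a:\Res T_a\to\pi_a\otimes B$ be the coaction followed by projection onto the lowest component. Then $\varphi_a$ is a comodule map that is injective on the socle, so it is injective.

Since $\pi_a$ is invertible, $\varphi_a\psi_a=\id\otimes\sigma$ for an endomorphism $\sigma$ of $B$. Restrict \eqref{eq:YD} to $\pi_a\otimes B$ and project the result onto $\pi_a\otimes B$. The coaction on $\pi_a$ is trivial, so the right side becomes the identity. The left side becomes the convolution $\tau*\sigma$, where $\tau$ acts on $B_j$ by $z^j$. The convolution inverse of $\tau$ is $S\tau$, so
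\begin{equation}\label{eq:shap}
\sigma|_{B_j}=\id+\sum_{i=1}^jz^i\,\mu(S\otimes\id)\Delta_{i,j-i}.
\end{equation}
Here $\Delta_{i,j-i}$ is the component of $\Delta$ with values in $B_i\otimes B_{j-i}$.

Let $Q\subseteq B$ be a subobject of finite length. Injectivity of $\sigma|_Q$ can be tested on the socle of $Q$, where it is a rank condition on finitely many matrices with entries polynomial in $z$. By \eqref{eq:shap} this condition holds at $z=0$, and hence for all but finitely many $z$. So for all but countably many $a$, the map $\psi_a$ embeds $\pi_a\otimes Q$ in $\Res T_a$.

There is an integer $\ell$ such that $\Res T_a$ has length $\ell$ for uncountably many $a$. Thus every such $Q$ has length at most $\ell$, and so does $B$. We may now take $Q=B$ and choose $a$ for which $\sigma$ is invertible. Then $\varphi_a$ is surjective as well as injective, so $\psi_a$ is an isomorphism. Comparing degrees shows that the highest degree of $B$ is $r$.
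\end{proof}

\begin{theorem}\label{thm:equiv}
The functor $\Phi:\Ofin\to\YD^B_B(\cC)$ is a braided tensor equivalence.
\end{theorem}

\begin{proof}
Fix $a$ as in Proposition \ref{prop:free}, and write $T=T_a$ and $\pi=\pi_a$. That proposition says that $\Phi(T)$ is the Yetter-Drinfeld module freely generated by the comodule $\pi$. So $\Hom_\cZ(\Phi(T),Z)=\Hom_\cD(\pi,Z)$ for all $Z$ in $\cZ$. Since every $W$ in $\Ofin$ is rigid, restriction also gives a bijection
\begin{equation}\label{eq:adj}
\Hom_\cZ(\Phi(W\boxtimes T),Z)\cong\Hom_\cD(\cF(W)\otimes\pi,Z).
\end{equation}
Taking $Z=\Phi(W_1)$, we find
\begin{align*}
\Hom_\cZ(\Phi(W\boxtimes T),\Phi(W_1))&\cong\Hom_\cD(\cF(W_1'\boxtimes W),\pi^{-1})\\
&\cong\Hom_V(W_1'\boxtimes W,T')\cong\Hom_V(W\boxtimes T,W_1).
\end{align*}
These spaces are finite dimensional and $\Phi$ is faithful, so $\Phi$ is bijective on morphisms out of $W\boxtimes T$. Every $W$ is a quotient of $W\boxtimes T'\boxtimes T$, and hence has a presentation by objects of this form. Since $\Phi$ is exact, it is fully faithful.

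Now let $Z$ be any object of $\cZ$. The $A$-module $Z\otimes\pi^{-1}$ is a quotient of an induced module, so there is a surjection $\cF(W)\otimes\pi\to Z$ in $\cD$. By \eqref{eq:adj}, it extends to a surjection $\Phi(W\boxtimes T)\to Z$ in $\cZ$. Applying the same argument to the kernel, we write $Z$ as the cokernel of a morphism between objects in the image of $\Phi$. Since $\Phi$ is full and exact, $Z$ lies in its essential image.
\end{proof}

\subsection{The Nichols algebra}

In this subsection we assume $p>m$. Let $U_+$ and $U_-$ be the even simple objects of $\cC$ with highest weights $\epsilon_1$ and $-\epsilon'_n$. With $\Pi$ denoting parity reversal, $X=U_+\otimes\Pi U_-$ is the simple object of Theorem \ref{thm:intro2}. It has degree $1$.

The degree-$j$ component of $\fB(X)$ is the image of the braided symmetrizer $\mathfrak S_j=\sum_{w\in S_j}c_w$ on $X^{\otimes j}$. Here $c_w$ is the action of the positive reduced braid lifting $w$.

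\begin{lemma}\label{lem:X}
There is an embedding $X\hookrightarrow B_1$.
\end{lemma}

\begin{proof}
For $\lambda=\epsilon_1$ or $\lambda=-\epsilon'_n$, the integers $(\lambda+\rho,\beta)$ are at most $m<p$. So \eqref{eq:stable} holds for all $s\geq1$, and $L(U_+)$ and $L(\Pi U_-)$ have standard highest weights $\epsilon_1$ and $-\epsilon'_n$. Their lowest conformal weight spaces are $\CC^{m|n}$ and its dual, so they are contragredient to each other.

By Corollary \ref{cor:top} and its dual, $\Res L(U_+)$ has highest component $U_+$ in degree $1$ and lowest component $(\Pi U_-)^*$ in degree $0$. By \eqref{eq:top}, the lowest component is not a quotient of $\cF(L(U_+))$. So the coaction has a non-zero component $U_+\to(\Pi U_-)^*\otimes B_1$. This gives a non-zero morphism $X\to B_1$, which is injective because $X$ is simple.
\end{proof}

\begin{lemma}\label{lem:sym}
The symmetrizer $\mathfrak S_r$ on $X^{\otimes r}$ is non-zero.
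\end{lemma}

\begin{proof}
The objects $U_+$ and $U_-$ come from the two mutually orthogonal summands $\gl(m)$ and $\gl(n)$. Since $X$ is odd,
\[
\mathfrak S_r=\sum_{w\in S_r}(-1)^{\ell(w)}c_w^+\otimes c_w^-\in\End(U_+^{\otimes r})\otimes\End(U_-^{\otimes r}).
\]

Under the Kazhdan-Lusztig equivalence, the braiding on $U_-\otimes U_-$ becomes the standard Hecke $R$-matrix. The Fock factor supplies the scalar that converts the $\fsl(n)$ normalization into the $\gl(n)$ normalization. In a suitably ordered weight basis $v_1,\dots,v_n$, it satisfies
\[
v_i\otimes v_i\mapsto\zeta^{-1}v_i\otimes v_i,\qquad v_i\otimes v_j\mapsto v_j\otimes v_i\quad(i<j).
\]
Let $\xi=v_1^{\otimes m}\otimes\dots\otimes v_n^{\otimes m}$. Write $w=w_1w_2$, with $w_2\in(S_m)^n$ and $w_1$ a minimal coset representative. Then $c_w^-\xi=\zeta^{-\ell(w_2)}w_1\xi$. Taking the diagonal matrix coefficient at $\xi$ in the second factor therefore sends $\mathfrak S_r$ to
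\begin{equation}\label{eq:anti}
\Big(\sum_{w\in S_m}(-\zeta^{-1})^{\ell(w)}c_w^+\Big)^{\otimes n}.
\end{equation}
It suffices to show that the sum in parentheses is non-zero. This is clear for $m=1$, so let $m\geq2$.

By the level-$(p-m)$ fusion rules, $\Hom(U_+^{\otimes m},\pi_1)$ is spanned by a single morphism $f$. In the first two factors, $f$ passes through the summand of $U_+\otimes U_+$ with highest weight $\epsilon_1+\epsilon_2$. The intertwining operator onto this summand has leading term $x^{-1/\kappa}u\wedge u'$, so the braiding acts on it by $-\zeta^{-1}$. The braid generators are conjugate to one another, so they all act on $f$ by this scalar. Composing $f$ with the sum in \eqref{eq:anti} thus multiplies $f$ by
\[
\sum_{w\in S_m}\zeta^{-2\ell(w)}=\prod_{j=1}^m\frac{1-\zeta^{-2j}}{1-\zeta^{-2}}.
\]
This is non-zero because $\zeta^2$ has order $p>m$.
\end{proof}

\begin{theorem}\label{thm:nichols}
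If $p>m$, then $B\cong\fB(X)$ as Hopf algebras in $\cC$.
\end{theorem}

\begin{proof}
For a Hopf algebra $Q$ in $\cC$, there is a morphism $Q\to I$ to an invertible object whose composition with the product is a non-degenerate pairing \cite{BKLT}. If $Q$ is connected and graded, this morphism must identify $I$ with the top component of $Q$. Every non-zero ideal then contains the top component. So a surjection between connected graded Hopf algebras in $\cC$ with the same top degree is an isomorphism. The same statement holds for negatively graded Hopf algebras.

Let $\widetilde B\subseteq B$ be the subalgebra generated by the copy of $X$ from Lemma \ref{lem:X}. It is a Hopf subalgebra because $B_1$ is primitive. The iterated product $X^{\otimes j}\to\widetilde B_j$ followed by the iterated coproduct $\widetilde B_j\to X^{\otimes j}$ is $\mathfrak S_j$. Hence there is a Hopf algebra surjection $\widetilde B\to\fB(X)$.

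By Proposition \ref{prop:free} and Lemma \ref{lem:sym}, all three of $B$, $\widetilde B$ and $\fB(X)$ have top degree $r$. So the surjections $\widetilde B\to\fB(X)$ and $B^*\to\widetilde B^*$ are isomorphisms.
\end{proof}

Theorems \ref{thm:equiv} and \ref{thm:nichols}, together with Proposition \ref{prop:free}, prove Theorem \ref{thm:intro2}.

\section{Fusion rules and projective objects}\label{sec:apps}

We return to the assumption $p\geq m$. The following corollaries are the higher-rank counterparts of the results on fusion rules and projective covers in \cite{CMY1}.

\begin{cor}
For $M$ in $\cC$ and $W$ in $\Ofin$, the module $K(M)\boxtimes W$ has a filtration with quotients $K(M\otimes(\Res W)_d)$, $d\in\CC$. In particular, $K(M_1)\boxtimes K(M_2)$ has a filtration with quotients
\[
K(M_1\otimes M_2\otimes B_j^*),\qquad0\leq j\leq mn.
\]
\end{cor}

\begin{proof}
The $V$-module underlying $M\otimes\cF(W)$ is $K(M)\boxtimes W$, and we tensor the degree filtration of $\cF(W)$ with $M$. For the second assertion, note that restriction is right adjoint to $\cF$. Under $\Phi$, it corresponds to the right adjoint of the forgetful functor $\cZ\to\cD$. This right adjoint is $P\mapsto(P^*\otimes B)^*$, so $\Res K(M_2)\cong M_2\otimes B^*$.
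\end{proof}

\begin{cor}
Every simple object of $\Ofin$ has a projective cover. If $I$ is injective in $\cC$, then $K(I)$ embeds in a module that is both projective and injective in $\Ofin$ and has a filtration with quotients $K(I\otimes B_j)$, $0\leq j\leq mn$.
\end{cor}

\begin{proof}
The cofree comodule $I\otimes B$ is injective in $\cD$. Its underlying $V$-module is injective because $\cF$ is exact, and projective because $\Ofin$ is rigid. The grading of $B$ gives the filtration.

The category $\cC$ has enough injectives, since this holds for its quantum group factor \cite{APW,Do} and its other factors are semisimple. Each $L(M)$ therefore embeds in an injective object of $\Ofin$. Dually, each simple object is a quotient of a projective object of finite length, and so it has a projective cover.
\end{proof}

\begin{remark}
For $m\neq n$, the superalgebra $V$ is the tensor product of $V_k(\fsl(m|n))$ with the Heisenberg algebra generated by $E$. The functor $\Res$ preserves the eigenvalue of $E_0$. Restricting to the eigenvalue $0$ gives the same results for $V_k(\fsl(m|n))$.
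\end{remark}

\end{document}
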